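\documentclass{article}
\usepackage{amssymb,amsmath}

\newcounter{punct}[section]
\renewcommand{\thepunct}{\thesection.\arabic{punct}}
\newcommand{\punct}[1]{\par\medskip\refstepcounter{punct}{\bf\boldmath\thepunct.\ #1}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\GL{\mathrm{GL}} \def\SL{\mathrm{SL}} \def\Sp{\mathrm{Sp}}
\def\Mat{\mathrm{Mat}} \def\Herm{\mathrm{Herm}} \def\Ind{\mathrm{Ind}}
\def\rk{\mathop{\mathrm{rk}}\nolimits}
\def\Z{\mathbb Z} \def\N{\mathbb N} \def\C{\mathbb C}
\def\F{\mathbb F} \def\T{\mathbb T} \def\V{\mathbb V}
\def\cF{\mathcal F} \def\cW{\mathcal W} \def\frh{\mathfrak h} \def\fro{\mathfrak o}
\def\EE{\mathsf E} \def\PP{\mathsf P} \def\1{\mathbf 1}
\def\la{\langle} \def\ra{\rangle} \def\ov{\overline} \def\sm{\smallskip}
\def\phi{\varphi} \def\le{\leqslant} \def\ge{\geqslant}

\begin{document}

\begin{center}
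\Large\bf Infinite-dimensional classical groups over rings\\ and Weil representations
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small Let $R$ be a countable ring. Let $G$ be an infinite-dimensional general linear, symplectic, orthogonal or unitary group over $R$, and let $K$ be its subgroup of integer matrices. We find all $K$-spherical functions on $G$. Each of them is supported by a group over a subring. There it is a matrix element of the Weil representation attached to a locally compact module with a compact open subgroup. For finite $R$ we also find all admissible unitary representations. They decompose discretely, and the irreducible ones are the summands of representations induced from Weil representations of groups preserving lattices. This applies, in every characteristic, to all $(G,K)$-pairs over finite fields defined by a ring and a subring.}

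\section{Formulation of results}

After an introduction and the notation, we state three theorems (Subsect.~\ref{ss:GL}--\ref{ss:adm}). Examples are given in Subsect.~\ref{ss:ex}, and earlier work is discussed in Subsect.~\ref{ss:links}.

\punct{Introduction.}
The representation theory of real infinite-dimensional classical groups deals with pairs $G\supset K$. Its two basic problems are to find the spherical functions and to find all admissible representations. Olshanski \cite{Ol1} constructed such representations by restricting the Weil and spinor representations.

In his paper \cite{Ner} on the group $\ov\GL$ of operators in a locally compact space $\V$ over a finite field, Neretin stresses that the theory over finite fields is far less developed. Pairs with a multiplication of double cosets are plentiful there, but their representations were understood only in isolated cases. We solve the first problem for classical groups over all countable rings, and the second over all finite rings.

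We take for $K$ the smallest natural subgroup, the group of integer matrices. A representation that is spherical or admissible for the group over a subring has the same property for $K$, so all pairs are treated at once. The answer is as follows.

\sm

--- A spherical function determines a subring $S\subset R$, a locally compact $S$-module $A$, and a compact open subgroup $A_0\subset A$. For groups preserving a form, $A$ also carries a quadratic form. These data determine the function up to a one-dimensional character.

\sm

--- Over a finite ring, the remaining admissible representations are obtained by changing the standard $S$-lattice in finitely many coordinates.

\sm

No topology is given on $R$. The module $A$ appears as a completion of the space of rows with respect to a random subgroup, which is the joint spectrum of certain commuting double cosets.

\punct{Notation.}\label{ss:not}
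Rings are associative, have a unit, and are finite or countable. Subrings contain the unit. Representations are unitary, and $\T$ is the unit circle. By $R^{(\infty)}$ we denote the module of finitely supported rows, with basis $f_1,f_2,\dots$. We set $\GL(\infty,R)=\bigcup\GL(n,R)$.

A {\it form ring} $(R,\Delta)$ is a ring with an involution $r\mapsto\bar r$ and an additive group $\Delta$ of symmetric elements such that $1\in\Delta$ and $\bar r\Delta r\subset\Delta$ for all $r$, cf. \cite{Bak}. Then all $r+\bar r$ lie in $\Delta$. Let $\Herm(R,\Delta)$ consist of the finite matrices $c=c^*$ with diagonal entries in $\Delta$. Write columns of $R^{2n}$ as $z=\binom xy$, denote the basis by $e_1,\dots,e_n,e'_1,\dots,e'_n$, and set
$$
B=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad [z,z']=z^*(B-B^*)z',\qquad \gamma(g)=B-g^*Bg .
$$
The group $\Sp(2n,R,\Delta)$ consists of the invertible matrices $g$ with $\gamma(g)\in\Herm(R,\Delta)$. It preserves $[\cdot,\cdot]$. The union of these groups is $\Sp(2\infty,R,\Delta)$. Over a field $\F$ of any characteristic we obtain:

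\sm

--- the symplectic group for $R=\Delta=\F$;

--- the unitary group for a separable quadratic extension $R$ of $\Delta=\F$;

--- the split orthogonal group for $R=\Mat(2,\F)$ with the adjugate involution and $\Delta=\F$.

\sm

The ring $R'\times R'^{\,\mathrm{op}}$ with the exchange involution gives $\GL(2\infty,R')$. We use the elements
$$
m(h)=\begin{pmatrix}h&0\\0&h^{*-1}\end{pmatrix},\qquad
u(c)=\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad
u(w,w')=u(w^*w'+w'^*w),
$$
where $h\in\GL(\infty,R)$, $c\in\Herm(R,\Delta)$, and $w,w'$ are rows.

Let $J\subset\N$ be finite. Let $z=\binom xy$ be a matrix whose columns are labelled by $J$ and have finite supports outside $J$. Let $d$ be a $J\times J$ matrix such that $c=d-z^*Bz\in\Herm(R,\Delta)$. Set
\begin{equation}
t_J(z,d)=u\begin{pmatrix}0&y\\y^*&c\end{pmatrix} m\begin{pmatrix}1&x\\0&1\end{pmatrix},
\label{eq:t}
\end{equation}
the second blocks corresponding to $J$. If $X,Y$ are the $J$-coordinates of a vector and $Z$ is the rest of it, this is the map $(Z,X,Y)\mapsto(Z+zX,\,X,\,Y+[z,Z]+dX)$. Hence
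\begin{gather}
t_J(z,d)\,t_J(z',d')=t_J(z+z',\,d+d'+[z,z']),\label{eq:t1}\\
g\,t_J(z,d)\,g^{-1}=t_J(gz,d),\qquad m(h)^{-1}t_J(z,d)\,m(h)=t_J(zh,h^*dh)\label{eq:t2}
\end{gather}
for $g$ supported outside $J$ and $h$ supported in $J$.

\sm

Throughout, $G$ is $\GL(\infty,R)$ or $\Sp(2\infty,R,\Delta)$. The subgroup $K$ is the image of $\SL(\infty,\Z)$ or of $\Sp(2\infty,\Z)$ respectively. It is perfect and contains the even permutations of indices. Let $G_n\subset G$ consist of the elements supported on the indices $\le n$, and let $K^n$ be the copy of $K$ on the indices $>n$.

For a representation $\pi$ in a space $H$, let $H_n$ be the space of $K^n$-fixed vectors and $P_n$ the projection to it. We call $\pi$ {\it admissible} if $\bigcup H_n$ is dense. A {\it spherical function} is a function $\phi(g)=\la\pi(g)\Omega,\Omega\ra$, where $\pi$ is irreducible and $\Omega\in H_0$ is a unit vector. Such a $\pi$ is admissible.

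\punct{Spherical functions on $\GL(\infty,R)$.}\label{ss:GL}
A {\it marked module} over a ring $S$ is a pair $(A,A_0)$ such that:

\sm

1) $A$ is a locally compact Abelian group and a left $S$-module, each $s\in S$ acting continuously;

2) $A_0$ is a compact open subgroup, which generates the module $A$ and contains no nonzero submodule.

\sm

We give $A_0$ Haar measure $1$. For a $k\times n$ matrix $a$ over $S$ set
$$
\nu(a)=\bigl[A_0^n:\{\zeta\in A_0^n:\ a\zeta\in A_0^k\}\bigr]<\infty .
$$

\begin{theorem}\label{th:GL}
For any ring $R$, the spherical functions on $\GL(\infty,R)$ are precisely the functions
\begin{equation}
\phi(g)=\begin{cases}
\psi(g)\,\bigl(\nu(g)\,\nu(g^{-1})\bigr)^{-1/2}, & g\in\GL(\infty,S),\\
0,& g\notin\GL(\infty,S),
\end{cases}
\label{eq:main}
\end{equation}
where $S\subset R$ is a subring, $(A,A_0)$ is a marked $S$-module, and $\psi:\GL(\infty,S)\to\T$ is a homomorphism, i.e., a character of $K_1(S)$. The function determines $S$, $\psi$, and the isomorphism class of $(A,A_0)$.
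\end{theorem}

For a subring $\fro$, the function (\ref{eq:main}) is $\GL(\infty,\fro)$-biinvariant if and only if it equals $1$ on this group. This means that $\fro\subset S$, $\fro A_0\subset A_0$, and $\psi$ is trivial on $\GL(\infty,\fro)$.

Let $\cF(A)$ be the infinite tensor product of copies of $L^2(A)$ with respect to the indicator of $A_0$, and let $\1$ be the product of these indicators. So $\cF(A)$ is the space $L^2$ on the restricted product $A^\infty$. The function $(\nu(g)\nu(g^{-1}))^{-1/2}$ is the matrix element at $\1$ of the natural representation of $\GL(\infty,S)$.

\sm

{\sc Remark.} If $R$ has prime characteristic $p$ and $A\ne0$, then $A^\infty$ is the space $\V$ of \cite{Ner} over $\F_p$. Thus the group of continuous operators in $\V$ is universal. Every spherical function with $A\neq 0$ over every ring of characteristic $p$ comes from its representation in $L^2(\V)$.
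\hfill$\boxtimes$

\punct{Spherical functions on the other classical groups.}\label{ss:Sp}
A {\it quadratic module} over a form ring $(S,\Lambda)$ is a marked module $(A,A_0)$ with two more structures.

\sm

1) A continuous symmetric bicharacter $\beta$ identifying $A$ with its dual, such that $\beta(sa,a')=\beta(a,\bar sa')$ and $A_0^\perp=A_0$.

2) Continuous functions $Q_b:A\to\T$, $b\in\Lambda$, such that $Q_1=1$ on $A_0$ and
\begin{equation}
\begin{gathered}
Q_{b+b'}=Q_bQ_{b'},\qquad Q_b(a+a')=Q_b(a)\,Q_b(a')\,\beta(a,ba'),\\
Q_{\bar sbs}(a)=Q_b(sa),\qquad Q_{s+\bar s}(a)=\beta(a,sa).
\end{gathered}
\label{eq:Q}
\end{equation}

For $c\in\Herm(S,\Lambda)$ and $\zeta\in A^n$ set $Q_c(\zeta)=\prod_iQ_{c_{ii}}(\zeta_i)\prod_{i<j}\beta(\zeta_i,c_{ij}\zeta_j)$. Then (\ref{eq:Q}) holds for matrices as well. For $z=\binom xy\in A^{2n}$ define an operator in $L^2(A^n)$ by
$$
U(z)F(\zeta)=\beta(y,\zeta)\,F(\zeta-x).
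$$
For $g\in\Sp(2n,S,\Lambda)$ there is a unitary operator $\omega(g)$, unique up to a scalar, such that
\begin{equation}
\omega(g)\,U(z)\,\omega(g)^{-1}=Q_{\gamma(g)}(z)\,U(gz),
\label{eq:weil}
\end{equation}
see \cite{Weil} and Subsect.~\ref{ss:weil}. We get the projective {\it Weil representation} of $\Sp(2\infty,S,\Lambda)$ in $\cF(A)$. Let $\Gamma_A$ be the subgroup generated by all $g$ with $\la\omega(g)\1,\1\ra\ne0$. A {\it lift} is a choice of scalars that makes $\omega$ a linear representation of $\Gamma_A$.

\begin{theorem}\label{th:Sp}
For any form ring $(R,\Delta)$, the spherical functions on the group $\Sp(2\infty,R,\Delta)$ are precisely the functions
\begin{equation}
\phi(g)=\begin{cases}\la\omega(g)\1,\1\ra,& g\in\Gamma_A,\\ 0,& g\notin\Gamma_A,\end{cases}
\label{eq:main2}
\end{equation}
where $(S,\Lambda)\subset(R,\Delta)$ is a form subring, $A$ is a quadratic module over it, and $\omega$ is a lift. The function determines these data up to isomorphism.
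\end{theorem}

{\sc Remarks.} a) In both theorems every value $|\phi(g)|^2$ is $0$ or the reciprocal of an integer, see (\ref{eq:abs}).

\sm

b) Let $R$ be a finite algebra over $\F_p$, $p\ne2$. Then $\Gamma_A=\Sp(2\infty,S,\Lambda)$ by (\ref{eq:abs}). A lift always exists, since the Weil representation of a symplectic group over $\F_p$ is linear \cite{Ger}. For general rings a lift exists when the metaplectic cocycle splits on $\Gamma_A$. We do not evaluate this cocycle.
\hfill$\boxtimes$

\punct{Admissible representations over finite rings.}\label{ss:adm}
Let $G=\Sp(2\infty,R,\Delta)$ with $R$ finite. Recall that this includes the groups $\GL$. Marked modules over a finite ring $S$ are finite, because $A_0$ embeds in $\prod_s(sA_0+A_0)/A_0$.

Let $\frh$ be the set of pairs $\lambda=(z,d)$, where $z$ is a finitely supported column and $d-z^*Bz\in\Delta$. It is a group, on which $R$ and $G$ act:
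$$
\lambda\lambda'=(z+z',\,d+d'+[z,z']),\qquad \lambda s=(zs,\bar sds),\qquad g\lambda=(gz,d).
$$
We write $e_i$, $e_i'$ for $(e_i,0)$, $(e_i',0)$. For $j$ outside the support of $z$ we write $t_j(\lambda)=t_{\{j\}}(z,d)$.

A {\it lattice of level $n$} over a form subring $(S,\Lambda)$ is a subgroup $L\subset\frh$ such that:

\sm

1) $Ls\subset L$ for $s\in S$, and $d,\,[z,z']\in S$ for all $(z,d),(z',d')\in L$;

2) $(0,b)\in L$ if and only if $b\in\Lambda$;

3) $e_i,e'_i\in L$ for $i>n$.

\sm

Let $\Gamma(L)$ be the group generated by $K^n$ and all $t_j(\lambda)$ with $j>n$, $\lambda\in L$.

Let $A$ be a quadratic module over $(S,\Lambda)$. A {\it Weyl system} is a family of unitary operators $W(\lambda,a)$, $\lambda\in L$, $a\in A$, such that
\begin{equation}
\begin{gathered}
W(\lambda\lambda',a)=W(\lambda,a)W(\lambda',a),\qquad W(\lambda s,a)=W(\lambda,sa),\\
W((0,b),a)=Q_b(a),\qquad W(\lambda,a+a')=\beta(a',da)\,W(\lambda,a)W(\lambda,a'),\\
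W(\lambda,a)W(\lambda',a')=\beta(a,[z,z']a')\,W(\lambda',a')W(\lambda,a).
\end{gathered}
\label{eq:W}
\end{equation}
These are the Heisenberg relations for the tensor product of $L$ and $A$; the commutator form may be degenerate. We also require a nonzero vector fixed by $W(e_i,a)$ and $W(e'_i,a)$ for all $a\in A_0$ and all large $i$. A {\it Weil representation of $\Gamma(L)$} is a linear representation $\omega$ in the space of an irreducible Weyl system such that $\omega(g)W(\lambda,a)\omega(g)^{-1}=W(g\lambda,a)$.

\begin{theorem}\label{th:adm}
Let $(R,\Delta)$ be a finite form ring and $G=\Sp(2\infty,R,\Delta)$.

\sm

{\rm a)} The group $\Gamma(L)$ has finite index in the stabilizer $G_L$ of a lattice $L$.

\sm

{\rm b)} For a Weil representation $\omega$ of $\Gamma(L)$, the representation $\Ind_{\Gamma(L)}^G\omega$ is admissible, and all its spaces $H_k$ are finite-dimensional.

\sm

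{\rm c)} Every admissible representation of $G$ is a direct sum of irreducible ones. The irreducible admissible representations are precisely the irreducible summands of the representations $\Ind_{\Gamma(L)}^G\omega$.
\end{theorem}

{\sc Remark.} This list is complete but has repetitions. We do not write the decompositions of the induced representations.
\hfill$\boxtimes$

\punct{Examples.}\label{ss:ex}
Each form subring $R_0\subset R$ defines a pair of groups. The embedding $R_0\subset R_0\times R_0^{\mathrm{op}}$ gives the pairs $\GL\supset\Sp$, $\GL\supset\mathrm O$, $\GL\supset\mathrm U$. Other choices give extensions of the ground field, block diagonal and parabolic subgroups, and the diagonal in a product of any number of copies of a classical group. We write out two cases over a finite field $\F$.

\sm

1) {\sc Products.} Consider $\GL(\infty,\F)^k$ with the diagonal subgroup. This is the analog of the products in \cite{Ner}, Subsect.~1.10. Here $R=\F^k$, and $S$ corresponds to a partition of $\{1,\dots,k\}$. For $S=R$, a marked module is given by a finite-dimensional space $D$ with subspaces $D_1,\dots,D_k$, any $k-1$ of which span $D$. Namely, $A=\bigoplus D_i$ and $A_0=\ker(A\to D)$. Let $l_i:A_0\to D_i\subset D$ be the projections. The spherical functions without zeros are
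$$
\phi(g_1,\dots,g_k)=\prod_i\psi_i(\det g_i)\cdot|\F|^{-\rk\left(\sum_i g_i\otimes l_i\right)},\qquad \prod_i\psi_i=1 .
$$
So the parameters are configurations of subspaces.

\sm

2) {\sc The group $\ov\GL$.} Let $R=\Mat(2,\F)$, and let $\fro$ be the triangular subring. Either $S=\fro$ and $A=0$, or $S=R$, $A=\F^k\oplus\F^k$, $A_0=\F^k\oplus0$. We get the functions $z^{\rk c}$, where $c$ is the lower left block and $z=0$ or $z=|\F|^{-k}$. These are the values predicted in \cite{Ner}, Subsect.~1.7.

\punct{Links with other works.}\label{ss:links}

{\sc A. Known cases.} Skudlarek \cite{Sku} found the characters of $\GL(\infty,\F)$; this is the case $k=2$ of the first example. Representations of $\GL(\infty,\F)$ admissible with respect to the whole group were classified by Olshanski \cite{Ol2}, see also Tsankov \cite{Tsa}. Neretin \cite{Ner-int} did the same over $\Z/p^k\Z$, $p\ne2$. In these two classifications $A=0$. Bufetov and Qiu \cite{BQ} found the spherical functions of two motion groups over local fields. Sphericity theorems and constructions of representations are contained in \cite{Ner-sph}, \cite{Ner-p}, \cite{Ner-W}. The closest Archimedean relative of Theorem~\ref{th:GL} is Nessonov's theorem \cite{Nes}. For characters in finite rank see \cite{Bek}, \cite{LL}, and for invariant random subgroups of $\SL(\infty,\F)$ see \cite{AL}. The groups of almost triangular matrices \cite{GKV} form a different subject.

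\sm

{\sc B. Borrowed tools.} Weak limits of permutations and Lemma~\ref{l:mult} are standard, see \cite{Ol1}, \cite{Ner}. Spectral measures of Abelian unipotent subgroups are used in \cite{Bek}, \cite{LL}, \cite{BQ}. The functions $Q_b$ are Weil's characters of second degree \cite{Weil}. Cyclic products of inner products are Bargmann's invariants \cite{Bar}. In Subsect.~\ref{ss:FJ} we pass to an eigenspace of the center of a unipotent radical, an idea taken from Howe's theory of rank \cite{Howe}.

\punct{Structure of the paper.}
Section~\ref{s:2} introduces the projections on which all proofs rest. Theorems \ref{th:GL}, \ref{th:Sp} and \ref{th:adm} are proved in Sections \ref{s:3}, \ref{s:4} and \ref{s:5}.

\section{Multiplicativity and two families of projections}\label{s:2}

In this section $\pi$ is an admissible representation of $G$.

\punct{Multiplicativity.}

\begin{lemma}\label{l:mult}
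{\rm a)} Let $\sigma_k\in K^n$ be permutations with $\sigma_k(j)\to\infty$ for each $j>n$. Then $\pi(\sigma_k)\to P_n$ weakly.

\sm

{\rm b)} If the supports of $g,h$ have no common index $>n$, then
$$P_n\pi(g)P_n\pi(h)P_n=P_n\pi(gh)P_n.$$

{\rm c)} A positive definite $K$-biinvariant function with $\phi(1)=1$ is spherical if and only if $\phi(gh)=\phi(g)\phi(h)$ for all $g,h$ with disjoint supports. In this case $\dim H_0=1$.
\end{lemma}

{\sc Proof.} a) Let $\eta\in H_M$. Any given element of $K^n$ fixes $\pi(\sigma_k)\eta$ for large $k$. So each weak limit point lies in $H_n$. It has the same inner products with $H_n$ as $\eta$, and hence equals $P_n\eta$.

b) For large $k$ the elements $g\sigma_kh\sigma_k^{-1}$ and $gh$ are conjugate by a permutation in $K^n$. Apply a).

c) By b), the operators $P_0\pi(g)P_0$ form a commutative $*$-semigroup. If $\pi$ is irreducible, it acts irreducibly in $H_0$. Then $\dim H_0=1$ and $\phi$ is multiplicative. Conversely, let $\phi$ be multiplicative and $\Omega$ cyclic. By b), $\|P_0\pi(g)\Omega\|=|\phi(g)|$. Hence $H_0=\C\Omega$, and $\pi$ is irreducible.
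\hfill$\square$

\punct{The projections.}\label{ss:proj}
Let $G=\GL(\infty,R)$. For a row $w$ and an index $j$ outside its support, set $h_j(w)=1+f_j^tw$. For $\eta,\eta'\in H_n$ the number $\la\pi(h_j(w))\eta,\eta'\ra$ is the same for all large $j$. So we have weak limits
$$
q_w=\lim_{j\to\infty}\pi(h_j(w)),\qquad p_v=\lim_{j\to\infty}\pi(1+vf_j),
$$
where $v$ is a column. We shall often use the following consequence of the invariance under permutations. {\it In a matrix element between vectors of $H_n$, a factor $q_w$ can be replaced by $\pi(h_j(w))$, where $j>n$ is any index that occurs nowhere else in the expression.} We call such an index {\it fresh}. The same rule holds for $p_v$.

For a matrix $a$, let $q_a$ be the product of the $q_w$ over its rows, and $p_a$ the product of the $p_v$ over its columns.

\begin{lemma}\label{l:proj}
{\rm a)} The $q_w$ are commuting orthogonal projections, and
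\begin{equation}
q_wq_{w'}=q_wq_{w+w'},\qquad \pi(g)^{-1}q_w\pi(g)=q_{wg}.
\label{eq:q}
\end{equation}
If $w$ is supported on the indices $\le n$, $\eta\in H_n$ and $j>n$, then $h_j(w)$ fixes $q_w\eta$. The $p_v$ have the same properties, with $\pi(g)p_v\pi(g)^{-1}=p_{gv}$.

\sm

{\rm b)} Let $p=p_{1_n}$ and $q=q_{1_n}$, where $1_n$ is the unit matrix. Then $pq=qp=P_0$ on $H_n$.
\end{lemma}

{\sc Proof.} a) For fresh $j,k$, the elements $h_j(w)$ and $h_k(w')$ commute. Conjugation by $h_k(f_j)\in K^n$ sends their product to $h_j(w)h_k(w+w')$. This gives commutativity and the first identity. The second is clear. Taking $w'=0$, we see that $q_w$ is an idempotent contraction, hence an orthogonal projection. It commutes with $K^n$, so $q_w\eta\in H_n$. Therefore $\la\pi(h_j(w))q_w\eta,q_w\eta\ra=\|q_w\eta\|^2$, and $q_w\eta$ is fixed.

b) Let $i,l\le n$ and let $j,k>n$ be distinct. The commutator of $1+f_i^tf_j$ and $1+f_k^tf_l$ lies in $K^n$. So $p$ and $q$ commute on $H_n$. A vector in $pqH_n$ is fixed by all $1+f_i^tf_j$ and $1+f_j^tf_i$ with $i\le n<j$, and these elements generate $K$.
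\hfill$\square$

\section{Spherical functions on $\GL(\infty,R)$}\label{s:3}

Here we prove Theorem~\ref{th:GL}. Fix a spherical function $\phi$. For a rectangular matrix $a$ set
$$
\rho(a)=\phi\begin{pmatrix}1&a\\0&1\end{pmatrix}=\|q_a\Omega\|^2=\|p_a\Omega\|^2 .
$$
We first find $\rho$, and then express $\phi$ through it.

\punct{The random subgroup.}\label{ss:N}
The joint distribution of the projections $q_w$ in the state $\Omega$ defines a random set $N=\{w:q_w=1\}\subset R^{(\infty)}$. Thus $\rho(a)$ is the probability that all rows of $a$ lie in $N$. By (\ref{eq:q}), $N$ is almost surely a subgroup. It contains the group $F$ generated by the $f_j$. Its law has three properties.

\sm

A. It is $K$-invariant. It is ergodic, since $H_0=\C\Omega$.

B. Events concerning rows supported on disjoint sets of indices are independent, since $\phi$ is multiplicative.

C. Let $w$ be supported on the indices $\le n$. The law conditioned on $w\in N$ is invariant under the substitutions $f_j\mapsto f_j+w$, $j>n$. Indeed, $h_j(w)$ fixes $q_w\Omega$.

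\sm

We regard $v\in F^n$ as a matrix with rows $v_1,\dots,v_n$. A function on $F^n$ is {\it periodic} if it factors through a finite quotient. It then has a mean value.

\begin{lemma}\label{l:mean}
Let $\SL(\infty,\Z)$ act ergodically on a probability space. Let $\Theta$ be a random function on $F^n$, $|\Theta|\le1$, such that each element $k$ transforms $\Theta(v)$ to $\Theta(vk)$. If $\Theta$ is almost surely periodic, then its mean value almost surely equals $\EE\,\Theta(f_1,\dots,f_n)$.
\end{lemma}

{\sc Proof.} Average $\Theta$ over the tuples $v_i=f_{M+i}+\sum_{j\le M}a_{ij}f_j$ with $1\le a_{ij}\le M!$. They all lie in the orbit of $(f_1,\dots,f_n)$, so the average has expectation $\EE\,\Theta(f_1,\dots,f_n)$. For large $M$ the average equals the mean value. The mean value is invariant, hence constant.
\hfill$\square$

\punct{The ring and the module.}\label{ss:module}
Set $S=\{s\in R:\rho(s)>0\}$ and $F_s=\{v\in F: sv\in N\}$. For a finite set $T\subset S$ containing $1$, set $N_T=\{w: Tw\subset N\}$.

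\begin{lemma}\label{l:S}
{\rm a)} Almost surely $N\subset S^{(\infty)}$.

\sm

{\rm b)} We have $s\in S$ if and only if $[F:F_s]<\infty$ almost surely.

\sm

{\rm c)} The set $S$ is a subring. We have $\rho(a)>0$ if and only if $a$ is a matrix over $S$.

\sm

{\rm d)} Almost surely $N=F+N_T$ for every $T$.
\end{lemma}

{\sc Proof.} a) Let $\PP(w\in N)>0$, and let $s$ be a coordinate of $w$. For large $j$ the events $w+sf_j\in N$ have the same positive probability. So two of them occur together with positive probability. Then $\rho(s)=\PP\bigl(s(f_j-f_k)\in N\bigr)>0$.

b) If the index is finite, then $\rho(s)=[F:F_s]^{-1}$ by Lemma~\ref{l:mean}. Conversely, let $s\in S$. Consider the set of $a\in\Z^M$ such that $f_{M+1}+\sum a_jf_j\in F_s$. Its density has expectation $\rho(s)$. The set is empty or is a coset of a subgroup of index $i_M$, where $i_M$ is the order of the image of $\Z^M$ in $F/F_s$. So $\EE\, i_M^{-1}\ge\rho(s)$. Letting $M\to\infty$, we get $\EE\,[F:F_s]^{-1}>0$. Now apply A.

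c) We have $1\in S$ and $F_s\cap F_t\subset F_{s-t}$, so $S$ is an additive group. Let $s,t\in S$. By B and C,
$$
\PP\bigl(sf_1\in N,\ t(f_2+sf_1)\in N\bigr)=\PP(sf_1\in N,\ tf_2\in N)>0 .
$$
By a), $ts\in S$. For a matrix $a$ over $S$ with $n$ columns, Lemma~\ref{l:mean} gives almost surely
\begin{equation}
\rho(a)^{-1}=\bigl[F^n:\{v:\text{ the rows of $av$ lie in $N$}\}\bigr]<\infty .
\label{eq:rho}
\end{equation}
For other matrices $\rho(a)=0$ by a).

d) The events $f_j\in N_T$ are independent and have a common probability $\varepsilon>0$. Let $w$ be supported on the indices $\le n$. By C,
$$
\PP\bigl(w\in N,\ f_j+w\notin N_T\text{ for all } n<j\le M\bigr)\le(1-\varepsilon)^{M-n}.
$$
Let $M\to\infty$.
\hfill$\square$

\sm

Fix a subgroup $N$ for which this lemma and all the identities (\ref{eq:rho}) hold. Set
$$
A=\varprojlim_T S^{(\infty)}/N_T,\qquad A_0=\varprojlim_T N/N_T .
$$
By b) and d), the groups $N/N_T$ are finite. So $A_0$ is compact and open, and the image of $F$ is dense in it. Each $s\in S$ acts continuously, since $sN_{Ts\cup\{1\}}\subset N_T$. We have $A=SF+A_0$, so $A_0$ generates $A$. The closure of $N_T$ is $\{a:Ta\subset A_0\}$, and these closures have zero intersection. Thus $(A,A_0)$ is a marked module, and (\ref{eq:rho}) becomes
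\begin{equation}
\rho(a)=\nu(a)^{-1}.
\label{eq:rhonu}
\end{equation}

\punct{The modulus and the phase.}
Let $g\in G_n$. We work in $H_n$ and use $p,q$ from Lemma~\ref{l:proj}.b. Conjugating $pq=P_0$, we see that $p_gq_{g^{-1}}$ is the projection to $\pi(g)\Omega$. The vector $q_{g^{-1}}\Omega$ is fixed by $q$, and $p_g\Omega$ is fixed by $p$. Therefore
\begin{equation}
|\phi(g)|^2=\la q_{g^{-1}}\Omega,\,p_g\Omega\ra=\la pq\,q_{g^{-1}}\Omega,\,p_g\Omega\ra=\rho(g^{-1})\,\rho(g).
\label{eq:mod}
\end{equation}
Together with Lemma~\ref{l:S}.c and (\ref{eq:rhonu}), this proves (\ref{eq:main}) with some function $\psi:\GL(\infty,S)\to\T$.

Take $g_1,g_2,g_3\in\GL(n,S)$. Set $\Omega_i=\pi(g_i)\Omega$, $p_i=p_{g_i}$, $q_i=q_{g_i^{-1}}$. Applying the identity $p_i(p_jq_j)q_i=p_j(p_iq_i)q_j$ to $\Omega_i$, we get
$$
\la\Omega_i,\Omega_j\ra\,p_i\Omega_j=\|q_j\Omega_i\|^2\,p_j\Omega_i .
$$
Hence $\la\Omega_i,\Omega_j\ra\,p'\Omega_j=\|q_j\Omega_i\|^2\,p'\Omega_i$ for $p'=p_1p_2p_3$. The vectors $p'\Omega_i$ and $q_j\Omega_i$ are nonzero, because their squared norms are values of $\rho$ at matrices over $S$. It follows that
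$$
\la\Omega_1,\Omega_2\ra\la\Omega_2,\Omega_3\ra\la\Omega_3,\Omega_1\ra>0 .
$$
For the triple $1,g,gh$ this means $\psi(gh)=\psi(g)\psi(h)$.

\punct{The converse statement and uniqueness.}\label{ss:uniq}
Let $(A,A_0)$ be any marked module. The group $\GL(n,S)$ acts in $L^2(A^n)$ by $F(\zeta)\mapsto|g|^{-1/2}F(g^{-1}\zeta)$, where $|g|$ is the modulus of $g$. The measure of $gA_0^n\cap A_0^n$ equals both $1/\nu(g^{-1})$ and $|g|/\nu(g)$. So the matrix element at $\1$ is $(\nu(g)\nu(g^{-1}))^{-1/2}$. Multiplication by $\psi$ and extension by zero preserve positive definiteness. The function (\ref{eq:main}) is biinvariant and multiplicative, hence spherical.

Clearly it determines $S$, $\psi$ and $\nu$. Let $\zeta_1,\zeta_2,\dots$ be independent Haar distributed elements of $A_0$. The law of the subgroup $\{w\in S^{(\infty)}:\sum w_i\zeta_i\in A_0\}$ is determined by $\nu$. Almost surely the $\zeta_i$ are dense in $A_0$. The groups $\{a:Ta\subset A_0\}$ form a base of neighborhoods of zero in $A$. So the completion of Subsect.~\ref{ss:module}, applied to this subgroup, almost surely returns $(A,A_0)$. Thus two marked modules with the same $\nu$ are completions with respect to one and the same subgroup. Theorem~\ref{th:GL} is proved.

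\section{Spherical functions on $\Sp(2\infty,R,\Delta)$}\label{s:4}

Here we prove Theorem~\ref{th:Sp}. We find $\phi$ on the elements $u(c)$, then on the elements $t_J(z,d)$, and then everywhere.

\punct{Weil operators.}\label{ss:weil}
Let $A$ be a quadratic module. We have
\begin{equation}
U(z)U(z')=\beta(z',Bz)^{-1}\,U(z+z').
\label{eq:UU}
\end{equation}
By the Stone--von Neumann--Mackey theorem \cite{Mac}, the family $U(z)$ is irreducible, and every continuous unitary family satisfying (\ref{eq:UU}) is a multiple of it. By (\ref{eq:Q}), the right-hand side of (\ref{eq:weil}) satisfies (\ref{eq:UU}). This defines $\omega(g)$. It is a projective representation, since $\gamma(gh)=\gamma(h)+h^*\gamma(g)h$. Up to scalars, $\omega(u(c))$ is multiplication by $Q_c$, and $\omega(m(h))$ is the operator of Subsect.~\ref{ss:uniq}.

The projection to $\1$ in $L^2(A^n)$ is $\int_{A_0^{2n}}U(z)\,dz$. The function $\la U(z)\1,\1\ra$ is the indicator of $A_0^{2n}$. Hence
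\begin{equation}
|\la\omega(g)\1,\1\ra|^2=\int_{A_0^{2n}\cap g^{-1}A_0^{2n}}Q_{\gamma(g)}(z)\,dz .
\label{eq:abs}
\end{equation}
On this group $\beta(z,\gamma(g)z')=1$, so the integrand is a character with values $\pm1$. Thus (\ref{eq:abs}) equals $0$ or $1/\nu(g)$. It equals $1$ for $g\in K$.

The group $\Gamma_A$ contains $K$ and $m(\GL(\infty,S))$. It also contains each $u(c)$ with $c\in\Herm(S,\Lambda)$. Indeed, $Q_c$ is a character on a small open subgroup. So for a suitable matrix $a$ it equals $1$ on $\{\zeta\in A_0^n:a\zeta\in A_0^k\}$. Then the matrix elements of $u\left(\begin{smallmatrix}c&a^*\\a&0\end{smallmatrix}\right)$ and $u\left(\begin{smallmatrix}0&a^*\\a&0\end{smallmatrix}\right)$ at $\1$ are nonzero.

\begin{lemma}\label{l:lift}
In any lift, $K$ fixes $\1$, the element $u(c)$ acts as multiplication by $Q_c$, and $m(h_j(w))$ acts as the substitution $F(\zeta)\mapsto F(h_j(w)^{-1}\zeta)$.
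\end{lemma}

{\sc Proof.} The statements hold up to characters of the groups concerned. The group $K$ and the elementary group of $S$ are perfect. On $\Herm(S,\Lambda)$ we get a character invariant under $\SL(\infty,\Z)$. Substituting $f_2\mapsto f_2+f_3$ in $u(f_1,sf_2)$, we see that it is trivial on off-diagonal matrices. Substituting $f_1\mapsto f_1+f_2$ in $u(f_1^*bf_1)$, we see that it is trivial.
\hfill$\square$

\sm

So (\ref{eq:main2}) is positive definite and biinvariant. Let $g,h$ have disjoint supports. Then $gh$ lies in $\Sp(2\infty,S,\Lambda)$ if and only if both factors do, and in this case they act on different tensor factors. So either $\phi(gh)=\phi(g)\phi(h)=0$, or $g,h\in\Gamma_A$ and $\phi(gh)=\phi(g)\phi(h)$. Hence (\ref{eq:main2}) is spherical.

\punct{The random quadratic module.}
Now let $\phi$ be any spherical function on $\Sp(2\infty,R,\Delta)$. By Lemma~\ref{l:mult}, $\phi\circ m$ is spherical on $\GL(\infty,R)$, and $\pi\circ m$ has the same spaces $H_n$ as $\pi$. So we have $p_v$, $q_w$, $N$ and $S$. A rotation in the plane $e_j,e_j'$ conjugates $m(h_j(w))$ to $u(f_j,w)$. Therefore, in any admissible representation,
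\begin{equation}
q_w=\lim_{j\to\infty}\pi\bigl(u(f_j,w)\bigr),
\label{eq:qu}
\end{equation}
and the rule of fresh indices applies to this formula too.

The spectral measure of $\Omega$ for the group of all $u(c)$ defines a random character $\xi$ of $\Herm(R,\Delta)$, with $\phi(u(c))=\EE\,\xi(c)$. By (\ref{eq:qu}), $N$ is a function of $\xi$. The properties A, B, C hold for the pair $(\xi,N)$ and the group $\SL(\infty,\Z)$, for the same reasons as before. For rows $w,w'$ and $b\in\Delta$ set
$$
\beta(w,w')=\xi(w^*w'+w'^*w),\qquad Q_b(w)=\xi(w^*bw).
$$
Then $\beta$ is a symmetric bicharacter, $\beta(sw,w')=\beta(w,\bar sw')$, and (\ref{eq:Q}) holds.

\begin{lemma}\label{l:form}
{\rm a)} Almost surely $N=F^\perp$ and $\beta(N,N)=1$. Also $\bar S=S$.

\sm

{\rm b)} Let $b\in T\cap\Delta$. Suppose that $f_1\in N_T$ implies $Q_b(f_1)=1$ almost surely. Then $Q_b=1$ on $N_T$ almost surely. In particular, $Q_1=1$ on $N$.
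\end{lemma}

{\sc Proof.} a) By (\ref{eq:qu}), $w\in F^\perp$ implies $w\in N$. Conversely, on the event $w\in N$ we have $\beta(f_j,w)=1$ for large $j$, since $u(f_j,w)$ fixes $q_w\Omega$. The substitution $f_j\mapsto f_j+f_i$ preserves this event. So $\beta(f_i,w)=1$ on it for all $i$.

The bicharacter $\beta(v',sv)$ on $F\times F$ has kernels $F_{\bar s}$ and $F_s$. If one has finite index, so does the other. Hence $\bar S=S$.

Let $w\in S^{(\infty)}$, and let $T$ contain all $\bar w_i$. Then $\beta(w,w')=\prod\beta(f_i,\bar w_iw')=1$ for $w'\in N_T$. If $w\in N$, we get $w\perp F+N_T=N$.

b) By C, almost surely for all $w\in N$ and all large $j$, the condition $f_j+w\in N_T$ implies $Q_b(f_j+w)=1$. Given $w\in N_T$, choose a large $j$ with $f_j\in N_T$. Then
$$
1=Q_b(f_j+w)=Q_b(f_j)\,Q_b(w)\,\beta(f_j,bw)=Q_b(w).
$$
For $b=1$, $T=\{1\}$ the hypothesis holds because $u(f_1^*f_1)\in K$.
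\hfill$\square$

\sm

Let $\Lambda$ be the set of $b\in S\cap\Delta$ for which there is a $T$ such that $Q_b=1$ on $N_T$ almost surely. Then $(S,\Lambda)$ is a form subring. Fix a typical $\xi$ and form the marked module $(A,A_0)$.

We have seen that $N\perp N$ and that each $w\in S^{(\infty)}$ is orthogonal to some $N_T$. So $\beta$ and the $Q_b$, $b\in\Lambda$, extend continuously to $A$. The equality $F^\perp=N$ gives $A_0^\perp=A_0$. The kernel of $\beta$ is a submodule contained in $A_0$, so it is zero. Thus the map from the compact group $A_0$ to the dual of $A/A_0$ is injective and has dense image. It is therefore an isomorphism, and so is the dual map from $A/A_0$ to the dual of $A_0$. Hence $A$ is a quadratic module.

\punct{Values on the elements $u(c)$.}

\begin{lemma}\label{l:u}
If $c\in\Herm(S,\Lambda)$ has size $n$, then $\phi(u(c))=\int_{A_0^n}Q_c(\zeta)\,d\zeta$. For all other $c$ we have $\phi(u(c))=0$.
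\end{lemma}

{\sc Proof.} Set $\Theta(v)=\xi(v^*cv)$ for $v\in F^n$. For $c\in\Herm(S,\Lambda)$ this is the periodic function $Q_c(v)$, and Lemma~\ref{l:mean} gives the first statement.

Now let $\phi(u(c))\ne0$. Let $F_{>n}$ be generated by the $f_j$, $j>n$. We have $\EE\,\Theta(v)=\phi(u(c))$ whenever $v_i\in f_i+F_{>n}$ for all $i$.

Fix $i,l\le n$, possibly equal. In $(f_1,\dots,f_n)$ add $f_j$ to the $i$-th row and $f_k$ to the $l$-th row. The value of $\Theta$ takes the form $a_jb_k\,\beta(f_j,c_{il}f_k)$ with $|a_j|=|b_k|=1$. Average it over $j$ and $k$ in two large disjoint sets. By the Cauchy--Schwarz inequality, applied twice, the fourth power of the modulus of this average is at most the average of
$$
\beta\bigl(f_j-f_{j'},\,c_{il}(f_k-f_{k'})\bigr).
$$
For $j\ne j'$, $k\ne k'$ this has expectation $\rho(c_{il})$. In the limit $|\phi(u(c))|^4\le\rho(c_{il})$, so $c_{il}\in S$.

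It remains to show that a diagonal entry, say $b=c_{11}$, lies in $\Lambda$. Let $w$ be the first row of $c$, and let $T$ consist of $1$ and all entries of $c$. Adding $v\in F_{>n}$ to $f_1$ multiplies $\Theta(f_1,\dots,f_n)$ by $Z(v)=Q_b(v)\beta(v,w)$. On $F'=F_{>n}\cap N_T$ the function $Q_b$ is a character with values $\pm1$, and $Z(v+v')=Z(v)Q_b(v')$ for $v'\in F'$. So $Z$ is periodic, and its mean value is zero unless $Q_b=1$ on $F'$.

Averaging over growing boxes in $F_{>n}$, we find that $\phi(u(c))$ is the expectation of $\xi(c)$ times this mean value. So with positive probability none of the events
$$
\{f_j\in N_T,\ Q_b(f_j)\ne1\},\qquad j>n,
$$
occurs. These events are independent and equiprobable, hence null. By Lemma~\ref{l:form}.b, $b\in\Lambda$.
\hfill$\square$

\punct{Values on the elements $t_J(z,d)$.}
Let the columns of $z$ lie in $R^{2n}$, let $J$ consist of indices $>n$, and let $c=d-z^*Bz$. Call $t=t_J(z,d)$ {\it integral} if $z$ is a matrix over $S$ and $c\in\Herm(S,\Lambda)$. For integral $t$ and $\zeta\in A^J$ set
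$$
\tau_\zeta(t)=Q_c(\zeta)\,U(z\zeta).
$$
By (\ref{eq:t1}) and (\ref{eq:UU}), $\tau_\zeta$ is a representation of the group of integral elements in $L^2(A^n)$.

\begin{lemma}\label{l:t}
If $t$ is integral, then $\phi(t)=\int_{A_0^J}\la\tau_\zeta(t)\1,\1\ra\,d\zeta$. Otherwise $\phi(t)=0$.
\end{lemma}

{\sc Proof.} Write (\ref{eq:t}) as $t=u\cdot m(h)$. Regard the rows $x_i,y_i$ of $x,y$ as rows supported on $J$. Then $h=\prod_{i\le n}h_i(x_i)$ and $u=u(c)\prod_{i\le n}u(f_i,y_i)$. The projection $q=q_{1_n}$ fixes $\Omega$ and commutes with $\pi(u)$. By Lemma~\ref{l:proj}.a, with $J$ in the role of $\{1,\dots,n\}$,
$$
q\,\pi(m(h))\Omega=\pi(m(h))\prod_iq_{f_i+x_i}\Omega=\pi(m(h))\,q_x\Omega=q_x\Omega .
$$
So $\phi(t)=\la\pi(u)q_x\Omega,\Omega\ra$. Here the indices $i\le n$ are fresh, and (\ref{eq:qu}) gives
$$
\phi(t)=\la\pi(u(c))\,q_yq_x\Omega,\Omega\ra=\phi\left(u\begin{pmatrix}c&z^*\\z&0\end{pmatrix}\right).
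$$
By Lemma~\ref{l:u}, this vanishes unless $t$ is integral. For integral $t$ it is the integral of $Q_c$ over $\{\zeta\in A_0^J:z\zeta\in A_0^{2n}\}$, as required.
\hfill$\square$

\punct{End of the proof of Theorem \ref{th:Sp}.}
Let $|J|=2n$. By (\ref{eq:t}), (\ref{eq:qu}) and Lemma~\ref{l:proj}.b, we have $P_n\pi(t_J(1,B))P_n=qp=P_0$ on $H_n$. By (\ref{eq:t2}), for $g\in G_n$ the projection to $\Omega_g=\pi(g)\Omega$ is
$$
\Pi_g=P_n\,\pi\bigl(t_J(g,B)\bigr)\,P_n .
$$
In particular, $|\phi(g)|^2=\phi(t_J(g,B))$. For this element $c=\gamma(g)$. Applying Lemma~\ref{l:t} to $g$ and $g^{-1}$, we see that $\phi$ vanishes outside $\Sp(2\infty,S,\Lambda)$.

For $g\in\Sp(2n,S,\Lambda)$, formula (\ref{eq:weil}) shows that the projection to $\omega(g)\1$ is
$$
\Pi'_g=\int_{A_0^J}\tau_\zeta\bigl(t_J(g,B)\bigr)\,d\zeta.
$$
Take disjoint sets $J_1,\dots,J_k$, and apply Lemmas \ref{l:mult}.b and \ref{l:t} to the product of the $t_{J_i}(g_i,B)$. We get
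\begin{equation}
\la\Pi_{g_1}\cdots\Pi_{g_k}\Omega,\Omega\ra=\la\Pi'_{g_1}\cdots\Pi'_{g_k}\1,\1\ra .
\label{eq:barg}
\end{equation}
For $k=1$ this says $|\phi(g)|=|\la\omega(g)\1,\1\ra|$. So $\phi$ vanishes outside $\Gamma_A$.

Join $g,h\in\Gamma_A$ by an edge if $\la\Omega_g,\Omega_h\ra\ne0$. This graph is connected. Choose unit vectors $\Omega'_g\in\C\,\omega(g)\1$ with $\Omega'_1=\1$. On the edges, the ratios $\la\Omega_g,\Omega_h\ra/\la\Omega'_g,\Omega'_h\ra$ have modulus $1$. By (\ref{eq:barg}), their product along any closed path through $1$ equals $1$. So we can change the phases of the $\Omega'_g$ to achieve $\la\Omega'_g,\Omega'_h\ra=\la\Omega_g,\Omega_h\ra$ for all $g,h$.

Normalize $\omega(g)$ by $\omega(g)\1=\Omega'_g$. Then $\omega(g)\Omega'_h=\epsilon(g,h)\Omega'_{gh}$ with $\epsilon(g,h)\in\T$ and $\epsilon(g,1)=1$. Comparing inner products, we see that $\epsilon(g,\cdot)$ takes equal values at the ends of an edge. So $\epsilon=1$. Thus $\omega$ is a lift, and (\ref{eq:main2}) holds.

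For uniqueness, start with any data in (\ref{eq:main2}). By Subsect.~\ref{ss:weil}, $S$ is the set of entries, and $\Lambda$ the set of diagonal entries, of the matrices $c$ with $\phi(u(c))\ne0$. By Lemma~\ref{l:lift}, $\phi$ determines the law of the character $c\mapsto Q_c(\zeta)$ for independent Haar distributed $\zeta_i\in A_0$. As in Subsect.~\ref{ss:uniq}, a typical such character returns the quadratic module by completion. The lift is determined by $\phi$, because the support of $\phi$ generates $\Gamma_A$.
\hfill$\square$

\section{Admissible representations}\label{s:5}

Here $R$ is finite, and we prove Theorem~\ref{th:adm}. For $\lambda=(z,d)\in\frh$ and a row $w$ supported on a set $J$ outside the support of $z$, write $t(\lambda,w)=t_J(zw,w^*dw)$. Thus $t_j(\lambda)=t(\lambda,f_j)$, $t(e_i,w)=m(h_i(w))$ and $t(e'_i,w)=u(f_i,w)$. By (\ref{eq:t1}),
\begin{equation}
\begin{gathered}
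t(\lambda\lambda',w)=t(\lambda,w)\,t(\lambda',w),\qquad t(\lambda s,w)=t(\lambda,sw),\\
t((0,b),w)=u(w^*bw),\qquad t(\lambda,w+w')=u(w',dw)\,t(\lambda,w)\,t(\lambda,w'),\\
t(\lambda,w)\,t(\lambda',w')=u(w,[z,z']w')\,t(\lambda',w')\,t(\lambda,w).
\end{gathered}
\label{eq:tw}
\end{equation}
The elements $u(c)$ supported in $J$ commute with all $t(\lambda,w)$. By (\ref{eq:t2}), we have $m(h)^{-1}t(\lambda,w)m(h)=t(\lambda,wh)$.

\punct{Stabilizers of lattices.}\label{ss:stab}
Here we prove statement a). Let $L$ have level $n$. Pairing with $e_i,e'_i$, we see that the coordinates with indices $>n$ of its elements lie in $S$. So $L$ is generated by the elements $e_is$, $e'_is$ with $i>n$, $s\in S$, and by its part $L_0$ supported on the indices $\le n$. In particular, there are finitely many lattices of a given level.

The elements of $L$ supported on the indices $>n$ are the pairs with $z$ over $S$ and $d-z^*Bz\in\Lambda$. So $K^n\subset G_L$. Next, let $\lambda=(z,d)\in L$ and $j>n$. Then $t_j(\lambda)$ sends $e_j$ to $e_j\cdot\lambda\cdot e'_jd$. It multiplies any element of $L$ with zero $e_j$-coordinate by some $e'_js$, $s\in S$. Hence $\Gamma(L)\subset G_L$.

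Notice that $K^{M-1}$ is generated by $K^M$, $t_{M+1}(e_M)$ and $t_{M+1}(e'_M)$. Indeed, the last element is $K^M$-conjugate to $m(h_{M+1}(f_M))$. So the generated group contains all even permutations of the indices $\ge M$, and the conjugates of $K^M$ by them exhaust $K^{M-1}$. Consequently, by (\ref{eq:t2}),
$$
gK^{M-1}g^{-1}\subset\Gamma(L)\qquad\text{for $g\in G_L\cap G_M$, $M>n$.}
$$

Take such a $g$ with $M>n+2|R|^2$. Let $\binom xy$ be the matrix with the two columns $ge_M$, $ge'_M$. We multiply $g$ on the left by elements $m(h)\in K^n\cap G_M$. Subtracting equal rows from one another, we leave at most $|R|^2$ nonzero rows of $x$ with indices $>n$. Using only the remaining indices, we then do the same for $y$. After a permutation, $ge_M$ and $ge'_M$ have zero $M$-th coordinates. Since $g$ preserves the form, so do $g^{-1}e_M$ and $g^{-1}e'_M$.

Let $\sigma\in K^{M-1}$ transpose $M$ and $M+1$. The element $\sigma(g\sigma g^{-1})\sigma\cdot g$ lies in $\Gamma(L)g$ and fixes $e_M$, $e'_M$, $e_{M+1}$, $e'_{M+1}$. So it lies in $G_{M-1}$. By induction, every coset of $\Gamma(L)$ in $G_L$ meets the finite group $G_{n+2|R|^2}$.

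\punct{The induced representations.}\label{ss:ind}
Here we prove statement b). Consider a Weyl system over a lattice of level $n$. For each $i>n$, the operators $W(e_i,a)$, $W(e'_i,a)$ generate the full matrix algebra of $L^2(A)$. These algebras commute with one another and with the finite-dimensional algebra $\cW_0$ generated by the $W(\lambda,a)$, $\lambda\in L_0$. So an irreducible system acts in $V_0\otimes\cF(A)$, where $V_0$ is an irreducible $\cW_0$-module.

By the Schur lemma and the perfectness of $K^n$, any action of $K^n$ compatible with the system is the action of Lemma~\ref{l:lift} on $\cF(A)$. Even permutations act by permuting the tensor factors. So the space of $K^n$-fixed vectors is $V_0\otimes\1$. The same holds for every larger level. In particular, $\Ind_{\Gamma(L)}^G\omega$ is admissible.

The group $K^k$ has no proper subgroups of finite index. Indeed, in a finite quotient the even permutations become trivial. Then any two elements commute there, while $K^k$ is perfect.

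So a $K^k$-fixed vector of the induced representation is supported by $K^k$-fixed cosets $g\Gamma(L)$. For such a coset the lattice $gL$ is $K^k$-invariant, hence has level $k$. By a), there are finitely many such cosets. Applying the above description to the Weyl system $W(g^{-1}\lambda,a)$ over $gL$, we see that each coset contributes a finite-dimensional space. This proves b).

An admissible representation with finite-dimensional $H_k$ is a direct sum of irreducible ones. Indeed, inside any nonzero subrepresentation choose one whose intersection with a suitable $H_k$ has minimal positive dimension. The cyclic span of this intersection is irreducible. So for c) it suffices to prove the following statement.

\sm

{\it Every admissible representation is spanned by vectors whose cyclic spans embed in finite sums of representations $\Ind_{\Gamma(L)}^G\omega$.}

\punct{The spherical character.}\label{ss:char}
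The set of spherical functions on $G$ is countable. Indeed, there are countably many finite quadratic modules. Let $L$ be the lattice of level $0$ over $(S,\Lambda)$. Then $\Gamma(L)\subset\Gamma_A\subset G_L$, and by Lemma~\ref{l:lift} all lifts agree on $\Gamma(L)$. By a), there are finitely many lifts.

Let $\pi$ be admissible. For $g\in G$ consider the weak limit of $\pi(\sigma_kg\sigma_k^{-1})$, where the permutations $\sigma_k$ move the support of $g$ to infinity. These limits lie in the center of $\pi(G)''$. As a function of $g$, the limit is positive definite, biinvariant and multiplicative. So the joint spectrum consists of spherical functions. It is countable, and $\pi$ is the direct sum of the joint eigenspaces.

We may therefore fix a spherical function $\phi$, with data $(S,\Lambda,A)$, and assume that
\begin{equation}
P_n\pi(g)P_n=\phi(g)P_n\qquad\text{for all $g$ supported on the indices $>n$.}
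\label{eq:char}
\end{equation}
Then a unit vector of $H_n$ is a spherical vector for the copy of $G$ on the indices $>n$. The action on it of $u(c)$, $m(h_j(w))$ and $q_w$, defined over $(S,\Lambda)$ and supported on these indices, can be computed in $\cF(A)$ by Lemma~\ref{l:lift}. There $q_w$ is multiplication by the indicator of $w\zeta\in A_0$.

\punct{Decomposition according to lattices.}
Set $\delta_j=\prod_{s\in S}q_{sf_j}$. In $\cF(A)$ this is the indicator of $\zeta_j=0$. Hence $|A_0|^{1/2}\delta_j$ is an isometry on $H_n$ for $j>n$. By (\ref{eq:qu}), $\delta_j$ commutes with $\pi(t_j(\lambda))$. For $\lambda=(z,d)\in\frh$ with $d\in S$, define the weak limit
$$
\theta_\lambda=\lim_{j\to\infty}|A_0|\,\pi(t_j(\lambda))\,\delta_j .
$$
It exists and obeys the rule of fresh indices, as in Subsect.~\ref{ss:proj}. It is a contraction, and $\pi(g)\theta_\lambda\pi(g)^{-1}=\theta_{g\lambda}$. If $\lambda$ is supported on the indices $\le n$, $\eta\in H_n$ and $j>n$, then
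\begin{equation}
\theta_\lambda\eta=\eta\quad\Longleftrightarrow\quad t_j(\lambda)\text{ fixes }\delta_j\eta .
\label{eq:theta}
\end{equation}

\begin{lemma}\label{l:theta}
The $\theta_\lambda$ are commuting orthogonal projections. On $H_n$ their joint spectrum consists of indicators of lattices of level $n$ over $(S,\Lambda)$.
\end{lemma}

{\sc Proof.} Let $\eta,\eta'\in H_n$ and let $j,k$ be fresh. Then
$$
\la\theta_\lambda\theta_{\lambda'}\eta,\eta'\ra=|A_0|^2\,\bigl\la\pi\bigl(t_j(\lambda)t_k(\lambda')\bigr)\delta_j\delta_k\eta,\ \delta_j\delta_k\eta'\bigr\ra .
$$
The vectors $\delta_j\delta_k\eta$ and $\delta_j\delta_k\eta'$ are fixed by $u(f_j,sf_k)$ and $m(h_j(sf_k))$ for all $s\in S$.

Suppose $[z,z']\in S$. By (\ref{eq:tw}), $\theta_\lambda$ and $\theta_{\lambda'}$ commute. Conjugation by $m(h_j(sf_k))$ turns $t_j(\lambda)t_k(\lambda')$ into $u(sf_k,df_j)\,t_j(\lambda)\,t_k(\lambda s\cdot\lambda')$. Therefore
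\begin{equation}
\theta_\lambda\theta_{\lambda'}=\theta_\lambda\,\theta_{\lambda s\cdot\lambda'}.
\label{eq:thth}
\end{equation}
Taking $\lambda'=(0,0)$ and $s=1$, we see that $\theta_\lambda$ is a projection.

Suppose $r=[z,z']\notin S$, and let $\theta_\lambda\eta=\eta$. The element $t_j(\lambda)$ fixes $\delta_j\delta_k\eta$. Conjugating $t_k(\lambda')$ by it, we get
$$
\la\theta_{\lambda'}\eta,\eta\ra=|A_0|^2\,\bigl\la\pi(t_k(\lambda'))\,\delta_k\cdot\pi(u(f_j,rf_k))\,\delta_j\eta,\ \eta\bigr\ra .
$$
For different $j$ the vectors $\pi(u(f_j,rf_k))\delta_j\eta$ are orthogonal. Indeed, by (\ref{eq:qu}) and (\ref{eq:char}) their inner products are multiples of values $\phi(u(c))$ with $r$ among the entries of $c$. These vanish by Lemma~\ref{l:u}. Letting $j\to\infty$, we get $\theta_{\lambda'}\theta_\lambda=0$. So all the projections commute.

By Lemma~\ref{l:u} again, $\theta_{(0,b)}$ equals $1$ for $b\in\Lambda$ and $0$ otherwise. For $i,j>n$ the elements $t_j(e_i)$, $t_j(e'_i)$ lie in $K^n$, so $\theta_{e_i}=\theta_{e'_i}=1$ on $H_n$. By (\ref{eq:thth}), at each point of the spectrum the set $\{\lambda:\theta_\lambda=1\}$ is closed under products and under the action of $S$. It is a subgroup, since $\frh$ is a torsion group. So it is a lattice.
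\hfill$\square$

\sm

Thus $H=\bigoplus_LH(L)$, where the $H(L)$ are the joint eigenspaces, and $\pi(g)H(L)=H(gL)$. The space $H_n$ is the sum of the spaces $H_n\cap H(L)$ over the lattices of level $n$.

\punct{Construction of a Weyl system.}\label{ss:FJ}

\begin{lemma}\label{l:FJ}
Let $L$ have level $n$, and let $\eta\in H_n\cap H(L)$. The $\Gamma(L)$-cyclic span of $\eta$ embeds in a finite sum of Weil representations of $\Gamma(L)$.
\end{lemma}

{\sc Proof.} Choose a finite set $J$ of indices $>n$ and a vector $\alpha\in A_0^J$ whose coordinates include all elements of $A_0$. Then $w\mapsto w\alpha$ maps $S^J$ onto $A$. Consider the finite group of all $u(c)$ with $c\in\Herm(S,\Lambda)$ supported on $J$. Let $\Pi$ be the projection to its eigenspace with the character $Q_c(\alpha)$.

A prime will denote the part of a group or lattice supported outside $J$, and $\Gamma'$ will denote the group $\Gamma(L')\subset G'$. By (\ref{eq:char}) and Lemma~\ref{l:mult}.b,
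$$
\la\pi(g)\Pi\eta,\Pi\eta\ra=\|\Pi\1\|^2\,\la\pi(g)\eta,\eta\ra\qquad\text{for } g\in G',
$$
and $\Pi\1\ne0$ in $\cF(A)$. Renumbering $\N\setminus J$ identifies $\Gamma'$ with $\Gamma(L)$ and does not change $\la\pi(g)\eta,\eta\ra$. So it suffices to study the $\Gamma'$-cyclic span of $\Pi\eta$.

\sm

{\it Step 1. A computation in $\cF(A)$.} There $\Pi$ is the indicator of a set on which $\beta(w\zeta,w'\zeta)=\beta(w\alpha,w'\alpha)$ for all $w,w'\in S^J$. On this set $w\zeta=0$ implies $w\alpha=0$. So the submodule $S^J\zeta\subset A$ maps onto $A$. Since $A$ is finite, $S^J\zeta=A$, and $w\alpha=0$ implies $w\zeta=0$. For an index $l>n$ outside $J$ we conclude:

\sm

(i) if $w\alpha=0$, then $m(h_l(w))$ and all $u(w,sf_l)$, $s\in S$, fix $\delta_l\Pi\eta$;

(ii) the vector $\delta_l\Pi\eta$ is the average of the vectors $\pi(t(e'_l,w))\Pi\eta$ over $w\in S^J$.

\sm

{\it Step 2. The system.} Let $\lambda\in L'$ and $w\alpha=0$, and take $l$ large. The elements $u(c)$ defining $\Pi$ lie in $\Gamma(L)$, so $\Pi\eta\in H(L)\cap H_{l-1}$. By (\ref{eq:theta}), $t_l(\lambda)$ fixes $\delta_l\Pi\eta$. By (i), so does its conjugate
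$$
t(\lambda,f_l+w)=u(w,df_l)\,t_l(\lambda)\,t(\lambda,w).
$$
Hence $t(\lambda,w)$ fixes $\delta_l\Pi\eta$. It commutes with $\delta_l$, which is injective on $H_{l-1}$. So it fixes $\Pi\eta$.

Let $V\subset\Pi H$ be the cyclic span of $\Pi\eta$ under all $t(\lambda,w)$ with $\lambda\in L'$, $w\in S^J$. By (\ref{eq:tw}), the elements with $w\alpha=0$ commute on $V$ with all the others. So they act trivially on $V$. Therefore
$$
W(\lambda,w\alpha)=\pi(t(\lambda,w))\big|_V
$$
is well defined, and (\ref{eq:tw}) turns into (\ref{eq:W}).

For $j\in J$ and $i>n$ outside $J$, the elements $t_j(e_i)$, $t_j(e'_i)$ lie in $K^n$ and commute with $\Pi$. So $\Pi\eta$ is fixed by $W(e_i,a)$ and $W(e'_i,a)$ for all $a\in A_0$. As in Subsect.~\ref{ss:ind}, $V=(\cW_0\Pi\eta)\otimes\cF(A)$. Decomposing the finite-dimensional module $\cW_0\Pi\eta$, we write $V$ as a finite sum of irreducible Weyl systems $V^{(k)}$. Each of them contains a nonzero vector $\eta_k\in\cW_0\Pi\eta$.

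\sm

{\it Step 3. Invariance.} By (\ref{eq:t2}), an element $g\in\Gamma'$ conjugates $t(\lambda,w)$ to $t(g\lambda,w)$. So it preserves $V^{(k)}$ as soon as it fixes a nonzero vector of $V^{(k)}$. The group $(K^n)'$ fixes $\eta_k$. Any other generator of $\Gamma'$ is $(K^n)'$-conjugate to an element $t_l(\lambda)$ with $l$ larger than all indices of $J$ and of the support of $\lambda$.

By (\ref{eq:tw}), all $t(\lambda,w)$ with $\lambda\in L'$, $w\in S^J$ lie in $\Gamma(L)$. So $\eta_k\in H(L)\cap H_{l-1}$, and $t_l(\lambda)$ fixes the nonzero vector $\delta_l\eta_k$. The operators $\delta_l$ and $\pi(t(e'_l,w))$ commute with the group elements generating $\cW_0$. Hence (ii) holds for $\eta_k$ as well, and $\delta_l\eta_k\in V^{(k)}$.

Thus each $V^{(k)}$ is a Weil representation of $\Gamma'$, and $\Pi\eta$ lies in their sum.
\hfill$\square$

\sm

{\sc End of the proof of Theorem \ref{th:adm}.} Let $V_\eta\subset H(L)$ be the $\Gamma(L)$-cyclic span of $\eta$. The spaces $H(gL)$, $g\in G/G_L$, are orthogonal, and $[G_L:\Gamma(L)]<\infty$. So the natural intertwining map $\Ind_{\Gamma(L)}^GV_\eta\to H$ is bounded. Its image contains $\eta$. By the polar decomposition and Lemma~\ref{l:FJ}, the $G$-cyclic span of $\eta$ embeds in a finite sum of representations $\Ind_{\Gamma(L)}^G\omega$. Such vectors $\eta$ span $H$. This is the statement required in Subsect.~\ref{ss:ind}.
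\hfill$\square$

\end{document}
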